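\documentclass[leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ot}{\otimes}
\newcommand{\co}{\colon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries Higher cohomology of Bernoulli and Gaussian actions}
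\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a Bernoulli action of the product of an infinite group and $n$ nonamenable groups. We prove that any measurable cocycle of degree at most $n$, with values in the circle or in any abelian Lie group, is cohomologous to a constant cocycle. The case $n=1$ is due to Popa, and the range of degrees is optimal. The proof uses the time shift of a cylindrical Brownian motion and also covers Gaussian actions. We deduce the same conclusion for $\SL_m(\Z)$ when $m \geq 4n+2$. In particular, the second cohomology group of a Bernoulli equivalence relation of $\SL_m(\Z)$ is $\Z/2\Z$ for $m \geq 10$. We also obtain a non-treeable equivalence relation whose cohomology vanishes in every positive degree.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Cohomology is one of the basic links between ergodic theory and von Neumann algebras. Let a countable group $\Gamma$ act freely and ergodically on a probability space $X$, preserving the measure. Feldman and Moore \cite{FM1}, \cite{FM2} showed that the groups $\HH^q(\Gamma,\LL^0(X,\T))$ depend only on the orbit equivalence relation $\cR$. The first of them describes the automorphisms of $\LL^\infty(X) \rtimes \Gamma$ which fix $\LL^\infty(X)$ pointwise, up to inner ones. The second parametrizes the Cartan inclusions whose equivalence relation is $\cR$.

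For an abelian Polish group $A$, the inclusion of the constant functions induces maps
\begin{equation}
\label{comparison}
\HH^q(\Gamma,A) \longrightarrow \HH^q\big(\Gamma,\LL^0(X,A)\big), \quad q \geq 0.
\end{equation}
Popa and Sasyk \cite{PoS} proved that \eqref{comparison} is bijective for $q=1$ and $A=\T$ in the case of a Bernoulli action of an infinite Kazhdan group. Popa's cocycle superrigidity theorems extend this to many other targets \cite{Pop1} and to products of an infinite group and a nonamenable group \cite{Pop2}. Further results can be found in \cite{PeS}, \cite{BTD} and \cite{Din}, and a very general form of Popa's theorem is given in \cite[Section 6]{NoV}. These theorems concern the degree $1$.

Popa raised the problem of computing the higher cohomology groups, and asked whether those of the Bernoulli actions of rigid groups also reduce to the cohomology of the group, see \cite{Pop3} and the discussion in \cite{Jia}. Jiang \cite{Jia} showed that property (T) alone does not suffice in degree $2$: he produced non-constant classes from $\HH^2(\Gamma,\Z\Gamma)$. On the positive side, cohomology can vanish for reasons of dimension, as it does in degree $2$ for treeable relations. We know of no earlier computation of the second cohomology group of a non-treeable relation. One difficulty is that the proofs in degree $1$ view a cocycle as a twisted representation of $\Gamma$ and look for an intertwiner. A cocycle of higher degree has no such interpretation.

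Our main result (Theorem \ref{Th-main}) solves this problem for products, in all degrees. If $\Gamma$ has a normal subgroup $G_0 \times G_1 \times \cdots \times G_n$, with $G_0$ infinite and $G_1,\ldots,G_n$ nonamenable, then for any Bernoulli action and any abelian Lie group $A$ the map \eqref{comparison} is bijective for $q \leq n$ and injective for $q=n+1$. No finiteness property of the groups is assumed, and the number of factors cannot be lowered (Proposition \ref{Prop-sharp}). The result passes from products to $\SL_m(\Z)$ for $m \geq 4n+2$ (Theorem \ref{Th-SL}). It follows that exactly \textit{two} Cartan inclusions lie over a Bernoulli relation of $\SL_m(\Z)$ when $m \geq 10$. It also follows that the vanishing of $\HH^q(\cR,\T)$ for all $q \geq 1$ does not force $\cR$ to be treeable.

Our Gaussian setting is the one used by Arhancet \cite{Arh} to dilate semigroups of Fourier multipliers. He lets the group act on the probability space of a cylindrical Brownian motion $\W$, and he combines two ingredients: the time shift, which commutes with this action, and the exponentials $\mathrm{e}^{\mathrm{i}\W(b)}$ of Hilbertian cocycles. Here the shift carries a cocycle continuously to an independent copy of itself, and the exponentials show that our theorem is sharp. In degree $1$, this use of a flow is Popa's malleability argument \cite{Pop1}, applied to Gaussian actions by Furman \cite{Fur}, and the obstruction given by exponentials appears in \cite{PeS}. The main new step is to prove that the flow does not move cohomology classes of higher degree. To this end we show that cocycles of small norm are coboundaries, by an induction on the number of factors. We borrow the scheme of halving a defect in a rescaled ultrapower from \cite{DGLT}, and we split this ultrapower in the manner of Kadec and Pe{\l}czy\'nski \cite{KaP}. For finite complexes, estimates of a similar nature are known as cosystolic expansion, see \cite{KKL}, \cite{EvK} and \cite{DLV}. Those results are not used here.

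Section \ref{sec:prelim} collects the probabilistic and homological tools. The main theorem and its optimality are proved in Section \ref{sec:main}. Section \ref{sec:appl} contains the applications to $\SL_m(\Z)$ and to Cartan subalgebras.

\section{Preliminaries}
\label{sec:prelim}

Acting groups are countable, probability spaces are standard and Hilbert spaces are real and separable. Actions preserve the measure, but they need not be free or faithful. We write $gf=f \circ g^{-1}$ for a function $f$, and $\LL^2_0(X)$ for the space of real square integrable functions of mean zero.

\paragraph{Spectral gap}
Let $G$ act ergodically on $X$, let $\kappa>0$ and let $u$ belong to the unit ball of $\LL^2_0(X)^m$ for some $m \geq 1$. The element of minimal norm in the closed convex hull of the orbit of $u$ is invariant, hence zero. So there is $g \in G$ with
\begin{equation}
\label{decorrelation}
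\langle gu,u \rangle \leq \kappa.
\end{equation}
The action has spectral gap if $\LL^2_0(X)$ has no almost invariant vectors. Suppose that this is the case and that $G$ is finitely generated. The Markov operator of the lazy simple random walk then has norm $<1$ on $\LL^2_0(X)$. Taking a power of this operator, we see that $g$ can be chosen in \eqref{decorrelation} with word length at most $L$, where $L$ depends on $\kappa$ and on the action but not on $u$.

\paragraph{Gaussian actions and the time shift}
Let $\pi$ be an orthogonal representation of $\Gamma$ on $K$. We denote by $X_\pi$ the probability space generated by a $K$-isonormal process $\W$. It carries the action determined by $g\W(\xi)=\W(\pi_g\xi)$, and $X_{\pi \oplus \rho}=X_\pi \times X_\rho$. For the regular representation $\lambda$, the space $X_\lambda$ is the Bernoulli action with nonatomic base.

Let $G$ be a subgroup of $\Gamma$. We say that $\pi$ is weakly mixing on $G$ if $\pi \ot \pi$ has no nonzero $G$-invariant vector. We say that $\pi$ has stable spectral gap on $G$ if $\pi \ot \pi$ has no almost $G$-invariant vectors. In each case $\pi|_G \ot \rho$ has the same property as $\pi \ot \pi$ for every representation $\rho$ of $G$, see \cite[Section 1]{PeS}. By the chaos decomposition, the action of $G$ on the Gaussian space of any multiple of $\pi$ is then ergodic in the first case and has spectral gap in the second. By Fell's absorption principle, $\lambda$ is weakly mixing on infinite subgroups and has stable spectral gap on nonamenable ones.

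As in \cite[Section 3]{Arh}, consider the Gaussian space $\Omega$ of the representation $\Id \ot \pi$ on $\LL^2(\R) \ot K$, together with the second quantization $(\theta_t)_{t \in \R}$ of the translations:
$$
\theta_t\W(\varphi \ot \xi)=\W\big(\varphi(\cdot-t) \ot \xi\big).
$$
This flow commutes with $\Gamma$, and $t \mapsto \theta_tf$ is continuous in measure for any measurable function $f$. The subspaces $1_{[0,1]} \ot K$ and $1_{[1,2]} \ot K$ and the orthogonal complement of their sum give an equivariant decomposition
\begin{equation}
\label{increments}
\Omega=X_\pi \times X_\pi \times Y,
\end{equation}
where $Y$ is the Gaussian space of a multiple of $\pi$. In the coordinates $(x_0,x_1,y)$, the map $\theta_1$ sends a function $c(x_0)$ to $c(x_1)$.

\paragraph{Group cohomology}
Our reference is \cite{Bro}. Let $E$ be a $\Gamma$-module and let $\Gamma_0$ be a normal subgroup such that $\HH^q(\Gamma_0,E)=0$ for $q<n$. The Hochschild--Serre spectral sequence shows that
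\begin{equation}
\label{HS}
\HH^q(\Gamma,E)=0 \text{ for } q<n, \quad \text{and the restriction } \HH^n(\Gamma,E) \to \HH^n(\Gamma_0,E)^{\Gamma} \text{ is injective.}
\end{equation}
We will use dimension shifting in the following form.

\begin{lemma}
\label{Lemma-shifting}
Let $n \geq 0$ and let $0 \to E_0 \to E_1 \to \cdots \to E_{n+1}$ be an exact sequence of $\Gamma$-modules. Suppose that $\HH^q(\Gamma,E_p)=0$ whenever $q<n$ and $p \geq 2$. Then $\HH^n(\Gamma,E_0) \to \HH^n(\Gamma,E_1)$ is injective.
\end{lemma}

\begin{proof}
The case $n=0$ is clear. For $1 \leq p \leq n$, let $K_p$ be the image of $E_p$ in $E_{p+1}$. We have $\HH^0(\Gamma,K_n) \subset \HH^0(\Gamma,E_{n+1})=0$. The exact sequences $0 \to K_p \to E_{p+1} \to K_{p+1} \to 0$ give $\HH^{n-p}(\Gamma,K_p)=0$ by descending induction on $p$. For $p=1$, the sequence $0 \to E_0 \to E_1 \to K_1 \to 0$ gives the result.
\end{proof}

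\paragraph{Measurable coefficients}
By an abelian Lie group we mean a second countable one, on which all groups act trivially. It is a finite product of copies of $\T$, copies of $\R$ and a countable discrete group. So it suffices to consider these three cases, and we do so in all proofs. We write $\T=\R/\Z$ additively. For $a \in A$, let $|a|$ be the distance to $0$ if $A=\T$, the absolute value truncated at $\frac12$ if $A=\R$, and $1_{a \neq 0}$ if $A$ is countable. We set
$$
M(X)=\LL^0(X,A), \qquad N(X)=M(X)/A.
$$
For $f \in M(X)$, the $\LL^p$-norm of the function $|f|$ is denoted by $\norm{f}_p$. We give $N(X)$ the quotient norm $\norm{f}=\inf_{a \in A}\norm{f-a}_2$, for which it is a complete separable metric group. Norms and seminorms on abelian groups are only required to be symmetric and subadditive.

\begin{lemma}
\label{Lemma-descent}
Let $\Gamma$ act on $Z$ and $Y$. The maps $(\partial f)(z,y_0,\ldots,y_p)=\sum_{i=0}^p(-1)^if(z,y_0,\ldots,\widehat{y_i},\ldots,y_p)$ form an exact sequence of $\Gamma$-modules
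$$
0 \to N(Z) \to N(Z \times Y) \to N(Z \times Y^2) \to \cdots.
$$
In particular, the sequence $0 \to N(Y) \to N(Y^2) \to N(Y^3) \to \cdots$ is exact.
\end{lemma}

\begin{proof}
Consider first the same complex with $M$ in place of $N$. Its first map is injective. Let $p \geq 1$ and let $f \in M(Z \times Y^p)$ satisfy $\partial f=0$. By Fubini's theorem, for almost every $y_0$ we have $f=\partial f'$, where $f'(z,\cdot)=f(z,y_0,\cdot)$. So this complex is exact. The subcomplex of constants is exact too, because its maps are alternately $\Id_A$ and $0$. Hence the quotient complex is exact. For the last assertion, let $Z$ be a point.
\end{proof}

\paragraph{Products of free groups}
Let $\Lambda=F_1 \times \cdots \times F_n$, where $F_i$ is free on a finite set $S_i$, and let $S=S_1 \sqcup \cdots \sqcup S_n$. A $q$-cell is a subset of $S$ with $q$ elements, at most one in each $S_i$. For a $\Lambda$-module $E$, let $C^q(E)$ be the group of families $(f_\alpha)$ of elements of $E$ indexed by the $q$-cells. It is zero for $q<0$ and for $q>n$. Define
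$$
(df)_\alpha=\sum_{j=0}^q(-1)^j(s_j-1)f_{\alpha \setminus \{s_j\}}, \quad \alpha=\{s_0,\ldots,s_q\},
$$
where the $s_j$ are listed by decreasing index of their factor. This is the cellular complex of a product of bouquets of circles, so it computes $\HH^*(\Lambda,E)$. In particular, $\HH^n(\Lambda,E)=C^n(E)/dC^{n-1}(E)$.

If we add a factor $F_{n+1}$, a $q$-cochain of the new complex is a pair $f=(f_0,(f_s)_{s \in S_{n+1}})$ with $f_0 \in C^q(E)$ and $f_s \in C^{q-1}(E)$. Its coboundary is
\begin{equation}
\label{cone}
d'f=\big(df_0,\ ((s-1)f_0-df_s)_{s \in S_{n+1}}\big).
\end{equation}

Suppose that $E$ has an invariant seminorm. For $f \in C^q(E)$ we set
$$
\norm{f}=\Big(\sum_\alpha\norm{f_\alpha}^2\Big)^{\frac12}, \qquad [f]=\inf_{w \in C^{q-1}(E)}\norm{f-dw}.
$$
The map $d$ is Lipschitz. We say that $C^*(E)$ is \textit{uniformly exact} in degree $q$ if there is a constant $C$ such that $[f] \leq C\norm{df}$ for all $f \in C^q(E)$.

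For $w \in C^q(M(X))$, we also use the function $|w|=(\sum_\alpha|w_\alpha|^2)^{1/2}$ on $X$. If $B \subset X$ is measurable, let $\partial B=\bigcup_{s \in S}(B \,\triangle\, sB)$. Since $(s-1)(1_Bw_\alpha)-1_B(s-1)w_\alpha=(1_{sB}-1_B)\,sw_\alpha$, we have
\begin{equation}
\label{Leibniz}
|d(1_Bw)-1_Bdw| \leq 1_{\partial B}\sum_{s \in S}s|w|.
\end{equation}

\paragraph{Rescaled ultrapowers}
Fix a probability space $X$, a free ultrafilter $\cU$ on the positive integers and a sequence $\varepsilon_k>0$ tending to $0$. We introduce three seminormed groups.
\begin{itemize}
\item $\tN$ consists of the sequences $f=(f_k)$ in $N(X)$ with $\norm{f_k}=O(\varepsilon_k)$. Its seminorm is $\lim_\cU\norm{f_k}/\varepsilon_k$.
\item $P$ consists of the sequences $p=(p_k)$ in $M(X)$ with $\norm{p_k}_2=O(\varepsilon_k)$ and $\lim_\cU\norm{p_k}_1/\varepsilon_k=0$. Its seminorm is $\lim_\cU\norm{p_k}_2/\varepsilon_k$.
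\item If $A$ is $\T$ or $\R$, then $V$ is the vector space of the sequences $\xi=(\xi_k)$ in $\LL^2_0(X)$ with $\sup_k\norm{\xi_k}_\infty<\infty$. Its seminorm is $\lim_\cU\norm{\xi_k}_{\LL^2}$. If $A$ is countable, then $V=0$.
\end{itemize}
Any sequence $g=(g_k)$ of automorphisms of $X$ acts isometrically on these groups, coordinate by coordinate. Define an equivariant homomorphism $J \co V \oplus P \to \tN$ by $J(\xi,p)=(\varepsilon_k\xi_k+p_k)$, where $\varepsilon_k\xi_k$ is read modulo $1$ if $A=\T$.

\begin{lemma}
\label{Lemma-splitting}
We have $\norm{J(\xi,p)}^2=\norm{\xi}^2+\norm{p}^2$, and $J$ has dense range.
\end{lemma}

\begin{proof}
Any element of $\tN$ lifts to a sequence $(f_k)$ in $M(X)$ with $\norm{f_k}_2=O(\varepsilon_k)$. In computing its seminorm, we need only consider constants $a_k$ with $|a_k|=O(\varepsilon_k)$. If $A$ is countable, such constants are eventually zero and $\norm{f_k}_1=\norm{f_k}_2^2$, so both assertions follow.

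Let $A$ be $\T$ or $\R$. For large $k$, we can write $a_k=\varepsilon_kt_k$ with $(t_k)$ bounded in $\R$. The triangle inequality gives $\big||x+y|^2-|x|^2-|y|^2\big| \leq 2|x||y|$ in $A$. We apply this with $x=\varepsilon_k(\xi_k-t_k)$ and $y=p_k$. The integral of $|x||y|$ is $O(\varepsilon_k\norm{p_k}_1)$, so
$$
\lim_\cU\varepsilon_k^{-2}\norm{\varepsilon_k\xi_k+p_k-a_k}_2^2=\norm{\xi}^2+\lim_\cU t_k^2+\norm{p}^2.
$$
The first assertion follows.

Now let $(f_k)$ be as above and put $h_k=|f_k|/\varepsilon_k$. The numbers $\phi(R)=\lim_\cU\int_{\{h_k \leq R\}}h_k^2$ increase to a finite limit $\phi_\infty$. Let $R_k$ be the largest positive integer $R \leq k$ such that $\int_{\{h_k \leq R\}}h_k^2 \leq \phi_\infty+1/R$, with $R_k=1$ if there is none. Each fixed $R$ satisfies this condition for $\cU$-almost all $k$, so $\lim_\cU R_k=\infty$. The functions $p_k=1_{\{h_k>R_k\}}f_k$ satisfy $\norm{p_k}_1/\varepsilon_k \leq R_k^{-1}\int h_k^2$, hence $p \in P$.

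Fix $R$. For large $k$, the function $1_{\{h_k \leq R\}}f_k$ is the image in $A$ of $\varepsilon_k\xi_k'$, where $\xi_k'$ is real and bounded by $R$. Subtracting the means, we obtain $\xi \in V$ with $\norm{f-J(\xi,p)}^2 \leq \phi_\infty-\phi(R)$. This tends to $0$ as $R \to \infty$.
\end{proof}

If $\Lambda$ acts on $X$, Lemma \ref{Lemma-splitting} and the continuity of $d$ show that cochains satisfy
\begin{equation}
\label{quotient-splitting}
[J(\xi,p)]^2=[\xi]^2+[p]^2, \quad \xi \in C^q(V),\ p \in C^q(P).
\end{equation}

\section{Cohomology of actions of product groups}
\label{sec:main}

We can now state the central theorem of the paper.

\begin{thm}
\label{Th-main}
Let $n \geq 0$ and let $\Gamma$ be a countable group with a normal subgroup of the form $G_0 \times G_1 \times \cdots \times G_n$. Consider an action of $\Gamma$ on $X$ of one of the following types.
\begin{enumerate}
\item It is the Gaussian action of a representation $\pi$ which is weakly mixing on $G_0$ and has stable spectral gap on each of $G_1,\ldots,G_n$.
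\item It is a Bernoulli action with arbitrary base, $G_0$ is infinite and $G_1,\ldots,G_n$ are nonamenable.
\end{enumerate}
Then for any abelian Lie group $A$ we have
\begin{equation}
\label{vanishing}
\HH^q\big(\Gamma,\LL^0(X,A)/A\big)=0, \quad 0 \leq q \leq n.
\end{equation}
Consequently, the map $\HH^q(\Gamma,A) \to \HH^q(\Gamma,\LL^0(X,A))$ is bijective for $q \leq n$ and injective for $q=n+1$.
\end{thm}

The analytic part of the proof consists of three lemmas and a proposition, in which the action need not be Gaussian. In these four statements, $\Lambda=F_1 \times \cdots \times F_n$ is a product of finitely generated free groups acting on a probability space $X$, and \textit{each $F_i$ acts with spectral gap}. The scale $(\varepsilon_k)$ is arbitrary.

The first lemma says that a class of top degree is moved by any symmetry which decorrelates a suitable test vector.

\begin{lemma}
\label{Lemma-displacement}
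Let $n \geq 0$ and let $E$ be $V$ or $P$. Suppose that $C^*(E)$ is uniformly exact in degree $n-1$. Then there is $\kappa>0$ with the following property. For any $v \in C^n(E)$, there is a sequence $(u_k)$ in the unit ball of some $\LL^2_0(X)^m$ such that
\begin{equation}
\label{displacement}
[v] \leq 4[gv-v]
\end{equation}
for every sequence $g=(g_k)$ of automorphisms of $X$ which commute with $\Lambda$ and satisfy $\langle g_ku_k,u_k \rangle \leq \kappa$.
\end{lemma}

\begin{proof}
We may suppose that $[v]>0$. Adding a coboundary to $v$ changes neither side of \eqref{displacement}, so we may also suppose that $\norm{v} \leq \frac76[v]$. Below, $u_k$ is taken to be $0$ when its denominator vanishes.

Let $E=V$. Take $\kappa=\frac18$ and $u_k=v_k/\norm{v_k}_{\LL^2}$. Then $\norm{\frac12(v+gv)}^2 \leq \frac{1+\kappa}{2}\norm{v}^2=\frac{9}{16}\norm{v}^2$. Therefore
$$
[v] \leq \norm{\tfrac12(v+gv)}+\tfrac12[v-gv] \leq \tfrac78[v]+\tfrac12[v-gv],
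$$
which gives \eqref{displacement}.

Let $E=P$. Let $C \geq 1$ be a constant of uniform exactness and put $D=2(2|S|+1)$. Choose an integer $r \geq 1$, and then $\kappa>0$, such that
\begin{equation}
\label{constants}
6C|S|r^{-\frac12} \leq \tfrac14, \qquad 4(D^{2r}+1)\sqrt{\kappa} \leq \tfrac14.
\end{equation}
Consider the Markov operator $Q=(2|S|+1)^{-1}\big(\Id+\sum_{s \in S}(s+s^{-1})\big)$ and the real functions
$$
a_k=\sum_{i \geq 0}2^{-i}Q^i|v_k|, \qquad u_k=\frac{a_k-\int a_k}{\norm{a_k}_{\LL^2}}.
$$
We have $|v_k| \leq a_k$ and $\norm{a_k}_{\LL^p} \leq 2\norm{v_k}_p$ for $p=1,2$. Since $Qa_k \leq 2a_k$, we also have
\begin{equation}
\label{Harnack}
D^{-1}a_k \leq sa_k \leq Da_k, \quad s \in S.
\end{equation}
Let $g$ be as in the statement and put $b_k=g_ka_k$. This function dominates $|g_kv_k|$. It also satisfies \eqref{Harnack}, because $g_k$ commutes with $\Lambda$. Moreover $\langle a_k,b_k \rangle \leq \kappa\norm{a_k}_{\LL^2}^2+\norm{a_k}_{\LL^1}^2$. By the definition of $P$, it follows that
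\begin{equation}
\label{overlap}
\lim_\cU\varepsilon_k^{-2}\langle a_k,b_k \rangle \leq 4\kappa\norm{v}^2 \leq 16\kappa[v]^2.
\end{equation}

Suppose that \eqref{displacement} fails. Then $v-gv=dw+e$ for some $w \in C^{n-1}(P)$ and some $e$ with $\norm{e} \leq \frac14[v]$. We have $\norm{dw} \leq 5[v]$. By uniform exactness, we can add a coboundary to $w$ so that $\norm{w} \leq 6C[v]$. We will cut out of $w$ the part which fills $v$.

Fix $k$ and set $B_j=\{a_k>D^{2j}b_k\}$. By \eqref{Harnack} for $a_k$ and $b_k$, we have $B_{j+1} \subset sB_j \subset B_{j-1}$ for $s \in S$. Hence $\partial B_j \subset B_{j-1} \setminus B_{j+1}$, and the sets $\partial B_2,\partial B_4,\ldots,\partial B_{2r}$ are disjoint. By \eqref{Leibniz}, one of the sets $B \in \{B_2,B_4,\ldots,B_{2r}\}$ satisfies
$$
\norm{d(1_Bw_k)-1_Bdw_k}_2 \leq |S|r^{-\frac12}\norm{w_k}_2.
$$
Outside $B$ we have $|v_k|^2 \leq a_k^2 \leq D^{4r}a_kb_k$. On $B$ we have $|g_kv_k|^2 \leq b_k^2 \leq a_kb_k$. Put $w_k'=1_Bw_k$. The identity
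$$
v_k-dw_k'=1_{X \setminus B}\,v_k+1_B\,g_kv_k+1_B\,e_k+\big(1_Bdw_k-d(1_Bw_k)\big)
$$
now gives
$$
\norm{v_k-dw_k'}_2 \leq (D^{2r}+1)\langle a_k,b_k \rangle^{\frac12}+\norm{e_k}_2+|S|r^{-\frac12}\norm{w_k}_2.
$$
The sequence $w'$ belongs to $C^{n-1}(P)$, since $|w_k'| \leq |w_k|$. Divide by $\varepsilon_k$ and take the limit along $\cU$. By \eqref{constants} and \eqref{overlap}, we obtain $[v] \leq \frac34[v]$, a contradiction.
\end{proof}

\begin{lemma}
\label{Lemma-exact}
\begin{enumerate}
\item The complexes $C^*(V)$, $C^*(P)$ and $C^*(\tN)$ are uniformly exact in every degree $q<n$.
\item Let $G$ be a group which acts ergodically on $X$ and commutes with $\Lambda$. If $v \in C^n(\tN)$ satisfies $[gv-v]=0$ for every sequence $g=(g_k)$ in $G$, then $[v]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By Lemma \ref{Lemma-splitting} and \eqref{quotient-splitting}, it is enough to treat $E=V$ and $E=P$. We use induction on $n$. There is nothing to prove for $n=0$. Suppose that the assertion holds for $\Lambda$, and add a factor $F_{n+1}$ with spectral gap.

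Let $\kappa$ be given by Lemma \ref{Lemma-displacement}, and let $L$ be the corresponding bound on the word length in \eqref{decorrelation} for $F_{n+1}$. For any $v \in C^n(E)$, the inequality \eqref{displacement} holds for some sequence $(g_k)$ in the ball of radius $L$ of $F_{n+1}$. This ball is finite, so the sequence is constant on a set of $\cU$. The triangle inequality then gives
\begin{equation}
\label{gap}
[v] \leq 4L\max_{s \in S_{n+1}}[sv-v], \quad v \in C^n(E).
\end{equation}

Let $f=(f_0,(f_s))$ be a cochain of degree $q \leq n$ for $\Lambda \times F_{n+1}$. By \eqref{cone}, both $\norm{df_0}$ and $[sf_0-f_0]$ are at most $\norm{d'f}$. So $[f_0] \leq C\norm{d'f}$ for a constant $C$, by the induction hypothesis if $q<n$ and by \eqref{gap} if $q=n$. Let $\eta>0$. After subtracting from $f$ a coboundary $d'(w_0,0)$, we have $\norm{f_0} \leq C\norm{d'f}+\eta$. By \eqref{cone} again, $\norm{df_s} \leq \norm{d'f}+2\norm{f_0}$. The cochains $f_s$ have degree $q-1<n$, so the induction hypothesis applies to them. After subtracting a coboundary $d'(0,(w_s))=(0,(-dw_s))$, we therefore also have $\norm{f_s} \leq C\norm{df_s}+\eta$. Letting $\eta \to 0$, we get $[f] \leq C'\norm{d'f}$ with $C'$ independent of $f$.

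2. Let $\eta>0$ and choose $(\xi,p)$ with $\norm{v-J(\xi,p)} \leq \eta$. By \eqref{quotient-splitting}, we have $[g\xi-\xi] \leq 2\eta$ and $[gp-p] \leq 2\eta$ for every sequence $g$ in $G$. By the first part, Lemma \ref{Lemma-displacement} applies to $\xi$ and to $p$, and \eqref{decorrelation} provides a suitable sequence for each of them. Thus $[\xi] \leq 8\eta$ and $[p] \leq 8\eta$, so that $[v] \leq 17\eta$.
\end{proof}

We return from the ultrapower to the group $N=N(X)$.

\begin{lemma}
\label{Lemma-filling}
There exist $\delta,C>0$ such that for any $w \in C^{n-1}(N)$ with $\norm{w} \leq \delta$ there is $w' \in C^{n-1}(N)$ with $dw'=dw$ and $\norm{w'} \leq C\norm{dw}$.
\end{lemma}

\begin{proof}
Otherwise, for each $k$ there is a counterexample $w_k$ for $\delta=1/k$ and $C=k$. Then $dw_k \neq 0$, and the number $\varepsilon_k=\inf\{\norm{w'} : dw'=dw_k\}$ satisfies $0<k\norm{dw_k} \leq \varepsilon_k \leq 1/k$. Without changing $dw_k$, we can suppose that $\norm{w_k} \leq 2\varepsilon_k$. At the scale $(\varepsilon_k)$, the cochain $w=(w_k) \in C^{n-1}(\tN)$ satisfies $\norm{dw}=0$ and $[w] \geq 1$. This contradicts Lemma \ref{Lemma-exact}.
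\end{proof}

\begin{prop}
\label{Prop-flow}
Let $G$ act ergodically on $X$ and commute with $\Lambda$. Let $(\theta_t)_{t \in \R}$ be a measure preserving flow on $X$ which is continuous in measure and commutes with $G$ and $\Lambda$. Then each $\theta_t$ fixes every $G$-invariant element of $\HH^n(\Lambda,N)$.
\end{prop}

\begin{proof}
Let $\delta$ and $C$ be as in Lemma \ref{Lemma-filling}. Call $v \in C^n(N)$ \textit{tame} if for every $g \in G$ there is $w_g \in C^{n-1}(N)$ such that $dw_g=gv-v$ and $\norm{w_g} \leq 2C\norm{v}$.

We first claim that there are $\delta_1,C_1>0$ such that any tame $v$ with $\norm{v} \leq \delta_1$ admits $w \in C^{n-1}(N)$ with
\begin{equation}
\label{halving}
\norm{w} \leq C_1\norm{v} \quad \text{and} \quad \norm{v-dw} \leq \tfrac12\norm{v}.
\end{equation}
If not, let $v_k$ be a counterexample for $\delta_1=1/k$ and $C_1=k$, and use the scale $\varepsilon_k=\norm{v_k}>0$. Put $v=(v_k) \in C^n(\tN)$. By tameness, $gv-v$ belongs to $dC^{n-1}(\tN)$ for every sequence $g$ in $G$. Lemma \ref{Lemma-exact} gives $w \in C^{n-1}(\tN)$ with $\norm{v-dw}<\frac12$. For $\cU$-almost all $k$ we then have $\norm{w_k} \leq k\varepsilon_k$ and $\norm{v_k-dw_k} \leq \frac12\varepsilon_k$, contrary to the choice of $v_k$.

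Decrease $\delta_1$ so that $(2C+2C_1)\delta_1 \leq \delta/2$. Let $v$ and $w$ be as in \eqref{halving} and put $v'=v-dw$. Then $gv'-v'$ is the coboundary of $w_g-gw+w$, whose norm is at most $\delta$. By Lemma \ref{Lemma-filling}, the cochain $v'$ is again tame. So we can iterate \eqref{halving}. The successive corrections decrease geometrically, and their sum converges since $N$ is complete. Hence \textit{every tame cochain of norm at most $\delta_1$ is a coboundary}.

Now let $c \in C^n(N)$ represent a $G$-invariant class, say $gc-c=dz_g$. Put $v_t=\theta_tc-c$, and choose $t_0>0$ such that $\norm{v_t} \leq \delta_1$ for $0 \leq t \leq t_0$. We show that these cochains are tame. Fix $g \in G$ and $t \in [0,t_0]$. Choose a subdivision $0=\tau_0 \leq \cdots \leq \tau_l=t$ such that the cochains $y_j=\theta_{\tau_{j+1}}z_g-\theta_{\tau_j}z_g$ have norm at most $\delta/2$. Suppose that
$$
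gv_{\tau_j}-v_{\tau_j}=dw_j \quad \text{with} \quad \norm{w_j} \leq 2C\norm{v_{\tau_j}},
$$
which is true for $j=0$ with $w_0=0$. Then $gv_{\tau_{j+1}}-v_{\tau_{j+1}}=d(w_j+y_j)$ and $\norm{w_j+y_j} \leq \delta$. Lemma \ref{Lemma-filling} gives the same property for $j+1$. Thus $v_t$ is tame, and so it is a coboundary. The set of $t$ for which $\theta_t$ fixes the class of $c$ is a subgroup of $\R$ containing $[0,t_0]$, so it is $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-main}]
The last assertion follows from \eqref{vanishing} and the long exact sequence of $0 \to A \to M(X) \to N(X) \to 0$.

We prove \eqref{vanishing} in the Gaussian case by induction on $n$, for all groups and all representations at once. By \eqref{HS}, we can suppose that $\Gamma=G_0 \times \cdots \times G_n$. Let $n=0$, and let $f \in M(X)$ be invariant modulo constants. Then $f(x_1)-f(x_0)$ is an invariant function on $X \times X$. It is constant by ergodicity, so $f$ is constant.

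Let $n \geq 1$. The induction hypothesis for the normal subgroup $G_0 \times \cdots \times G_{n-1}$ gives \eqref{vanishing} for $q<n$. It remains to treat $q=n$.

We begin by replacing $G_1,\ldots,G_n$ with free groups. The absence of almost invariant vectors for $\pi \ot \pi$ is witnessed by a finite subset of $G_i$. So there are finitely generated free groups $F_i$ and homomorphisms $F_i \to G_i$ along which $\pi$ still has stable spectral gap. Write $\Gamma=G_1 \times \Gamma'$. By the induction hypothesis, $\HH^q(\Gamma',N(X))=0$ for $q<n$. By \eqref{HS}, the restriction from $\Gamma$ to $\Gamma'$ is injective in degree $n$. It factors through the pull-back to $F_1 \times \Gamma'$, which is therefore injective in degree $n$ too. Repeating this for $G_2,\ldots,G_n$, we embed $\HH^n(\Gamma,N(X))$ in $\HH^n(G_0 \times \Lambda,N(X))$, where $\Lambda=F_1 \times \cdots \times F_n$.

Stable spectral gap implies weak mixing. So the induction hypothesis applies to $\Lambda$, with $F_1$ in the role of $G_0$, and gives
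\begin{equation}
\label{lower}
\HH^q(\Lambda,N(Z))=0, \quad q<n,
\end{equation}
for the Gaussian space $Z$ of any multiple of $\pi$. By \eqref{HS} once more, it suffices to show that any $G_0$-invariant class $\gamma \in \HH^n(\Lambda,N(X))$ is zero.

Consider the space $\Omega=X \times X \times Y$ of \eqref{increments}. On this space $G_0$ is ergodic and each $F_i$ has spectral gap, so Proposition \ref{Prop-flow} applies to the time shift. Let $c$ represent $\gamma$. The class of $c(x_0)$ in $\HH^n(\Lambda,N(\Omega))$ is $G_0$-invariant, hence fixed by $\theta_1$. In other words, $c(x_1)-c(x_0)$ is a coboundary on $\Omega$. So $\gamma$ lies in the kernel of the composition
$$
\HH^n\big(\Lambda,N(X)\big) \xrightarrow{\ \partial\ } \HH^n\big(\Lambda,N(X^2)\big) \longrightarrow \HH^n\big(\Lambda,N(X^2 \times Y)\big).
$$
Lemma \ref{Lemma-descent} provides the two exact sequences
\begin{gather*}
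0 \to N(X) \to N(X^2) \to N(X^3) \to \cdots, \\
0 \to N(X^2) \to N(X^2 \times Y) \to N(X^2 \times Y^2) \to \cdots.
\end{gather*}
All their terms satisfy \eqref{lower}. By Lemma \ref{Lemma-shifting}, both maps of the composition are injective. Hence $\gamma=0$, which settles the Gaussian case.

Finally, let $X$ be a Bernoulli action of $\Gamma$ and let $Y=[0,1]^\Gamma$. For $p \geq 1$, the space $X \times Y^p$ is a Bernoulli action with nonatomic base. It is isomorphic to $X_\lambda$, so it satisfies \eqref{vanishing} by the Gaussian case. By Lemmas \ref{Lemma-shifting} and \ref{Lemma-descent}, the group $\HH^q(\Gamma,N(X))$ embeds in $\HH^q(\Gamma,N(X \times Y))=0$ for $q \leq n$.
\end{proof}

The theorem requires $n+1$ factors in degree $n$. The exponentials of a Gaussian cocycle show that $n$ factors are not enough, even if all of them are nonamenable.

\begin{prop}
\label{Prop-sharp}
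Let $n \geq 1$, $\Lambda=\F_2^n$ and $X=X_\lambda$. Then the map $\HH^n(\Lambda,\T) \to \HH^n(\Lambda,\LL^0(X,\T))$ has uncountable cokernel.
\end{prop}

\begin{proof}
Since $\HH^{n+1}(\Lambda,\T)=0$, the cokernel is $\HH^n(\Lambda,N)$. For one free group, the adjoint $d^* \co \ell^2(\F_2)^2 \to \ell^2(\F_2)$ has a nonzero kernel, by comparison of von Neumann dimensions. A tensor product of $n$ vectors of this kernel gives a unit vector $b \in C^n(\ell^2(\Lambda))$ with $d^*b=0$. Since $\W$ is equivariant, the cochain $\W(b)$ is orthogonal to $dC^{n-1}(\LL^2(X))$. Let $c_t \in C^n(N)$ be $t\W(b)$ modulo $1$, that is, $\mathrm{e}^{2\pi\mathrm{i}t\W(b)}$ in multiplicative notation. It suffices to show that the subgroup of those $t \in \R$ for which $c_t$ is a coboundary is countable.

Suppose that $c_t=dw_t$ for uncountably many $t$. The pairs $(t,w_t)$ lie in a separable metric group. Taking differences, we find a sequence of nonzero numbers $t \to 0$ for which $c_t$ has a primitive of norm tending to $0$. By Lemma \ref{Lemma-filling}, there is then a primitive of norm $O(|t|)$. Lift it to a real cochain $w$ with $\norm{w}_{\LL^2}=O(|t|)$. We have
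$$
dw-t\W(b)=a+z,
$$
where $a$ is constant with components in $[-\frac12,\frac12]$ and $z$ is integer valued. Since $|a| \leq |a+z|$ pointwise, both $a$ and $z$ are $O(|t|)$ in $\LL^2$. In particular, the set $\{z \neq 0\}$ has measure $O(t^2)$. The scalar product with $\W(b)$, which has mean zero, gives
$$
|t|=|\langle z,\W(b) \rangle| \leq \norm{z}_{\LL^2}\norm{1_{\{z \neq 0\}}\W(b)}_{\LL^2}=o(|t|).
$$
This is impossible.
\end{proof}

\section{Special linear groups and Cartan subalgebras}
\label{sec:appl}

We need some facts about simplicial complexes, which may be infinite. A pure complex $\Delta$ of finite dimension is Cohen--Macaulay if the link of each simplex, including the empty one, has zero reduced integral homology below its dimension. This property is preserved by barycentric subdivision.

It is also preserved by the following operation, known as rank selection \cite{Bac}. Let $T$ be a set of vertices which meets every maximal simplex exactly once, and let $\Delta'$ be the full subcomplex on the other vertices. Then $\Delta'$ is Cohen--Macaulay of dimension $\dim\Delta-1$. Indeed, let $L$ and $L'$ be the links in $\Delta$ and $\Delta'$ of a simplex of $\Delta'$. The group $\HH_j(L,L')$ is the direct sum of the groups $\widetilde{\HH}_{j-1}(\mathrm{lk}_L(v))$ over the vertices $v \in T \cap L$, so it vanishes for $j<\dim L$. The exact sequence of the pair gives $\widetilde{\HH}_j(L')=0$ for $j<\dim L-1$.

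The split building of $\Z^m$ is the order complex of the poset of pairs $(U,U')$ of nonzero submodules with $\Z^m=U \oplus U'$. The order is inclusion in the first variable and reverse inclusion in the second. Its $p$-simplices correspond to the ordered decompositions $\Z^m=U_0 \oplus \cdots \oplus U_{p+1}$ into nonzero summands. Charney \cite[Theorem 1.1]{Cha} proved that it has the homotopy type of a wedge of spheres of dimension $m-2$. The link of a simplex is the join of the split buildings of the $U_i$. Hence the split building is Cohen--Macaulay.

\begin{thm}
\label{Th-SL}
Let $n \geq 1$ and $m \geq 4n+2$. For any Bernoulli action of $\Gamma=\SL_m(\Z)$ on $X$ and any abelian Lie group $A$, the map $\HH^q(\Gamma,A) \to \HH^q(\Gamma,\LL^0(X,A))$ is bijective for $q \leq n$ and injective for $q=n+1$.
\end{thm}

\begin{proof}
Put $l=\lfloor m/2 \rfloor$, so that $l \geq 2n+1$. In the split building, keep only the vertices $(U,U')$ for which the rank of $U$ is one of $2,4,\ldots,2l-2$. By rank selection, we obtain a Cohen--Macaulay complex of dimension $l-2$. Its simplices are decompositions all of whose summands have rank at least $2$. Take its barycentric subdivision, and delete the barycenters of the simplices of dimension less than $n-1$. By rank selection again, the resulting complex $\Delta$ is Cohen--Macaulay of dimension $l-2-(n-1) \geq n$.

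A simplex $\sigma$ of $\Delta$ is a chain of decompositions ordered by refinement. Its stabilizer $\Gamma_\sigma$ is the stabilizer of the finest one, say $U_0 \oplus \cdots \oplus U_r$, where $r \geq n$. It has the normal subgroup $\SL(U_0) \times \cdots \times \SL(U_r)$, all of whose factors are nonamenable. The restriction of a Bernoulli action to a subgroup is a Bernoulli action. So Theorem \ref{Th-main} gives $\HH^q(\Gamma_\sigma,N)=0$ for $q \leq n$, where $N=N(X)$.

Let $\mathcal{C}^p$ be the $\Gamma$-module of simplicial $p$-cochains of $\Delta$ with values in $N$. It is a product of modules coinduced from the groups $\Gamma_\sigma$. By Shapiro's lemma, $\HH^q(\Gamma,\mathcal{C}^p)=0$ for $q \leq n$. The reduced homology of $\Delta$ vanishes below the degree $n$, so the sequence
$$
0 \to N \to \mathcal{C}^0 \to \cdots \to \mathcal{C}^n
$$
is exact. Lemma \ref{Lemma-shifting} now gives $\HH^q(\Gamma,N)=0$ for $q \leq n$, and we conclude as in Theorem \ref{Th-main}.
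\end{proof}

We do not claim that the bound $4n+2$ is optimal. In particular, we leave open the second cohomology group for $3 \leq m \leq 9$.

For the orbit equivalence relation $\cR$ of a free action, we have $\HH^q(\cR,A)=\HH^q(\Gamma,\LL^0(X,A))$ by \cite{FM1}. By \cite{FM2}, the isomorphism classes of Cartan inclusions with equivalence relation isomorphic to $\cR$ correspond to the orbits of $\mathrm{Aut}(\cR)$ in $\HH^2(\cR,\T)$. So for the free actions covered by Theorem \ref{Th-main} or Theorem \ref{Th-SL} with $n \geq 2$, each of these inclusions is of the form $\LL^\infty(X) \subset \LL^\infty(X) \rtimes_\omega \Gamma$ for a \textit{scalar} $2$-cocycle $\omega$ on $\Gamma$. We finish with three explicit cases.

\begin{cor}
\label{Cor-Cartan}
Let $\cR$ be the orbit equivalence relation of a Bernoulli action of $\Gamma$ with nontrivial base.
\begin{enumerate}
\item If $\Gamma=\SL_m(\Z)$ with $m \geq 10$, then $\HH^2(\cR,\T)=\Z/2\Z$. Up to isomorphism, there are exactly two Cartan inclusions with relation $\cR$.
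\item Let $\Gamma$ be the Kazhdan group $\mathrm{St}_5(\Z)^3$, where $\mathrm{St}_5(\Z)$ is the Steinberg group. Then $\HH^1(\cR,\T)=\HH^2(\cR,\T)=0$. The only Cartan inclusion with relation $\cR$ is $\LL^\infty(X) \subset \LL^\infty(X) \rtimes \Gamma$.
\item Let $\Gamma$ be the finitely generated group $G \wr G$, where $G$ is Higman's group on four generators. Then $\HH^q(\cR,A)=0$ for every $q \geq 1$ and every abelian Lie group $A$.
\end{enumerate}
None of these relations is treeable.
\end{cor}

\begin{proof}
The actions are essentially free. For $m \geq 5$, the group $\mathrm{St}_m(\Z)$ is the universal central extension of the perfect group $\SL_m(\Z)$, and the kernel is $\Z/2\Z$ \cite[\S5 and \S10]{Mil}. Hence $\HH^2(\SL_m(\Z),\T)=\Z/2\Z$. The first point follows from Theorem \ref{Th-SL}, since $\mathrm{Aut}(\cR)$ fixes the zero class.

The integral homology of $\mathrm{St}_5(\Z)$ vanishes in degrees $1$ and $2$, and so does that of its cube by the K\"unneth formula. The second point follows from Theorem \ref{Th-main} with $n=2$.

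Higman's group contains $\F_2$ and is acyclic \cite{DyV}. The normal subgroup $\bigoplus_G G$ of $G \wr G$ is acyclic by the K\"unneth formula, so $G \wr G$ is acyclic by the Hochschild--Serre spectral sequence. For every $n$, this normal subgroup is a product of $n+1$ nonamenable groups. Theorem \ref{Th-main} gives the third point.

Each of the three groups contains $\F_2 \times \Z$. By \cite{Gab}, free actions of this group are not treeable, and subrelations of treeable relations are treeable. This proves the last assertion.
\end{proof}

\end{document}
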